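# Nondeterminism Helps Two-Way Pushdown Automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two-way nondeterministic pushdown automata accept strictly more languages than deterministic ones. More generally, for every k, some language accepted nondeterministically with k heads is not accepted deterministically with 2k−1 heads. The separation follows from an unconditional n^{2k−ε} time lower bound on deterministic random access machines. In particular, CFL reachability on sparse graphs has no deterministic truly subquadratic word-RAM algorithm. Such bounds were previously known for multitape Turing machines, which does not suffice for the separation. We also prove a converse, up to two heads, of Cook's fast simulation of deterministic two-way pushdown automata.

## 1. Introduction

Let 2DPDA(k) and 2NPDA(k) be the classes of languages accepted by deterministic and nondeterministic pushdown automata with k two-way input heads. For k = 1 we write 2DPDA and 2NPDA. Whether 2DPDA = 2NPDA is a question as old as the model, which dates from 1967 [9]; see Galil [8] for the early problems of the area. To my knowledge, whether 2DPDA(k) = 2NPDA(k) has remained open for every k.

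### Previous results

- Cook [6] showed that the union over k of either family equals P. His simulation removes nondeterminism at the cost of a constant factor in the number of heads. See also Sudborough [14].
- On a random access machine (RAM), 2DPDA(k) languages can be decided in time O(n^k) [7], and 2NPDA(k) languages in time O(n^{3k}) [1].
- Balasubramanian, Chistikov and Majumdar [2] proved that the hardest 2NPDA(k) language is linear-time equivalent to intersection non-emptiness of one PDA and k−1 NFAs. They gave conditional lower bounds for this problem. Swernofsky and Wehar [15] had proved an unconditional bound n^{Ω(k)}, which says nothing for small k.
- The strongest unconditional bound is due to Balasubramanian and Majumdar [3]: no deterministic **multitape Turing machine** solves this problem in time O(n^{2k−ε}).

The last result does not separate the automaton classes. Cook's O(n^k) algorithm uses random access, and its generic simulation on a Turing machine takes time n^{2k} polylog n. This is consistent with [3].

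### New results

Let TIME(n^c) be the class of languages decidable in time O(n^c) on a deterministic word RAM. We allow polylogarithmic word length and arbitrary polynomial-time instructions (Section 2).

**Theorem 1.** For every k ≥ 1, 2NPDA(k) ⊄ 2DPDA(2k−1). In particular **2DPDA ≠ 2NPDA**, and 2DPDA(k) ≠ 2NPDA(k) for every k.

**Theorem 2.** For every k ≥ 1 there is a language U_k ∈ 2NPDA(k) that is not in TIME(n^{2k−ε}) for any ε > 0. The same RAM lower bound holds for intersection non-emptiness of one PDA and k−1 NFAs, where n is the bit size of the instance. No deterministic RAM solves Dyck-2 reachability on graphs with n edges in time O(n^{2−ε}).

Dyck-2 reachability asks whether an edge-labelled directed graph has a walk between two given vertices that spells a balanced word over two kinds of brackets. It is the standard complete case of CFL reachability [5].

**Theorem 3.** For every real c ≥ 2,

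$$\mathrm{TIME}(n^c)\subseteq \mathrm{2DPDA}(\lfloor c\rfloor+2)\qquad\text{and}\qquad \mathrm{TIME}(n^c)\subseteq \mathrm{2NPDA}(\lfloor c/2\rfloor+2).$$

**Corollary 4.** For k ≥ 1, 2DPDA(2k+1) ⊆ 2NPDA(k+2). Moreover, let d(k) be the least d with 2NPDA(k) ⊆ 2DPDA(d), and let γ_k = inf{c : 2NPDA(k) ⊆ TIME(n^c)}. Then

$$2k\le\gamma_k\le d(k)\le\lfloor\gamma_k\rfloor+2\le 3k+2 .$$

Thus nondeterminism saves about half of the heads of *every* deterministic automaton. Also, the number of heads needed for determinization equals the time exponent of the class, up to an additive two.

### Method and credit

Our construction resembles that of [2]. There, a long name is distributed over k small automata. A copy is left on the stack while the automata walk around a triangle, and it is checked on return. In [2] the names denote cliques. Here they denote places in an arbitrary RAM computation. The proof has three steps.

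1. We simulate T steps of a RAM by a small recursive program whose only long variable has (1+o(1)) log T bits and is edited **in place** (Section 3).
2. A nondeterministic pushdown machine evaluates this program while holding only half of that variable (Section 4). This halving is due to [3], building on Behrend [4]. We prove the variant we need.
3. The remaining bits are distributed over k heads as in [2], and we diagonalize (Section 5).

Step 1 is the new technical ingredient. It builds on the simulations of RAMs by cyclic circuits of Heath, Kolesnikov and Ostrovsky [11] and Heath [10]. From these we take read-once memory and online routing by radix sort. Their bounds on the number of gates are not enough for our purpose, even with logspace uniformity. Merely holding the names of two gates at once costs 2 log T bits, which cancels the whole gain of step 2. We show that the entire simulation can be run on a single name.

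## 2. Models

Logarithms are binary. All our language classes are closed under finite changes, so we ignore short inputs.

### Random access machines

A RAM with word length w has 2^w cells of w bits each and a w-bit internal state. In one step, the state determines an address. The state and the content of that cell then determine the new state and the new content. These maps are computable in time poly(w).

Initially, cells 0,…,n−1 hold nonzero codes of the input symbols, and everything else is zero. Designated state bits signal halting and the verdict. Since w can be increased and several registers packed into the state, this model covers the word RAM with any usual instruction set.

We write m for the bit length of n. In TIME(n^c) we allow w = Cm^C for any integer constant C. We also use the class E_α of languages decidable in RAM time O(2^{αn}) with w = Cn^C.

**Fact 5** ([7], [1]). 2DPDA(k) ⊆ TIME(n^k) and 2NPDA(k) ⊆ TIME(n^{3k}).

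These results are usually stated for one head. The algorithms are respectively linear and cubic in the number of triples (state, head positions, top stack symbol). For k heads this number is O(n^k).

### Recursive circuits

Let I be an input, indexed from 0 and padded with blanks (code 0) to length 2^m. For a bit vector u with at least m coordinates, put addr(u) = Σ_{i=1}^m u_i 2^{i−1}.

A *recursive circuit* of width D ≥ m is a finite set of gates, which may refer to each other cyclically. A gate is evaluated at an argument u ∈ {0,1}^D as follows.

| Gate | Evaluation at u |
|---|---|
| BIT(i) | Return u_i. |
| INPUT(σ) | Return 1 if I[addr(u)] = σ, and 0 otherwise. |
| NOT(g) | Return 1 − g(u). |
| FLIP(i,g) | Return the value of g at u with bit i flipped. |
| AND(g₁,g₂) | Evaluate g₁(u). If it is 0, return 0. Otherwise return g₂(u). |

The value is undefined if this recursion does not terminate. Note that AND evaluates its second operand only when needed. The *output* of the circuit is the value of a designated gate at 0^D. Its *size* is the number of gates, and m is its *address length*.

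### Register PDAs

A *register PDA* has a finite control, a binary stack, and a register X of S ≥ m bits. A transition changes the control state. It may also test or set one specified register bit, push or pop a bit, or test the symbol I[addr(X)].

The machine starts with X = 0 and an empty stack. It accepts by reaching its final state with an empty stack. Its *size* is the number of control states and transitions; register values are not counted.

## 3. Simulating a RAM in place

**Proposition 6.** Fix a RAM M. Given integers m ≤ τ ≤ w, one can construct in space O(log w) a recursive circuit of size poly(w), address length m, and width D with

$$\tau\le D\le\tau+\log w+O(1),$$

that has the following property. If |I| < 2^m and M, with word length w, halts on I within 2^τ steps, then the output of the circuit on I is defined and equals the verdict of M.

The rest of this section proves the proposition. Fix such an input I.

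### 3.1 A history that is read only once

**Lemma 7.** For some L = τ + ⌈log w⌉ + O(1), there are strings s_0,…,s_{2^L−1} of length poly(w), and functions ptr and next, with the following properties. The functions are independent of I and computable in time poly(w), given m, τ and w. Write p(t) = ptr(s_t).

1. p(t) ∈ {⊥, 0, …, t}, and no value other than ⊥ occurs twice among the p(t).
2. s_t = next(t, I[t mod 2^m], s_{t−1}, s_{p(t−1)}), where nonexistent arguments are replaced by ⊥.
3. The last string contains the verdict of M at a fixed position.

*Proof.* Each s_t consists of a working area and one *record*. The number t serves as a reference to that record. Setting p(t) requests a record, which becomes available in the next step.

Represent the memory of M by a binary tree of depth w. A leaf is a record containing a word. An internal node is a record containing two references. A null reference stands for an all-zero subtree. The working area holds the state of M and a reference to the root, initially null.

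To access a cell, request the nodes on its root-to-leaf path one by one, keeping copies in the working area. Null references need no request. Perform the step of M. Then write fresh records for the whole path, from the leaf up, and update the root reference. This takes O(w) history steps.

Every node requested during an access is replaced during that access. So, between accesses, the nodes reachable from the root form a tree none of whose records has been requested. Hence no tree record is requested twice.

To load the input, put I[t] in the record of s_t for each t < 2^m. Then request each of these records once, and store it in cell t by an access as above. Now simulate M. After it halts, copy its verdict forward and make no more requests. The number of steps needed is O(w(2^m + 2^τ)) = O(w2^τ). ∎

It remains to obtain s_{p(t)} from the argument t without holding both t and p(t).

### 3.2 Routes

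Call t a *request* if p(t) ≠ ⊥, and call p(t) its *target*. Identify numbers below 2^L with strings a = a_L⋯a_1, where a_1 is the least significant bit.

There are *stages* λ = L, L−1, …, 0, each with 2^L *slots*. We write a slot of stage λ as a = πρ, where the *prefix* π has L−λ bits and ρ has λ bits.

- In stage L, slot t is *filled at time t*. Its content is p(t), possibly ⊥.
- In stage λ < L, list the requests whose targets begin with π in increasing order, counting from 0. If the ρ-th request is t, then slot πρ is *filled at time t*, with content p(t).

Targets are distinct, so there are enough slots. In every stage, the filled slots with a given prefix form an initial segment, and their filling times increase. In stage 0, request t fills slot p(t).

Fix λ ≥ 1 and a request t. Its *source* a = πρ is its slot in stage λ. Its *colour* χ is bit λ of its target. Its *destination* a\* is its slot in stage λ−1. Thus a\* = πχρ\*, where ρ\* counts the slots before a that have prefix π and hold a request of colour χ.

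The request moves from source to destination by correcting one bit at a time, lowest bit first. At *step* (λ,j), for 0 ≤ j ≤ λ, it *visits the node*

$$(\chi,\ a_L\cdots a_{j+1}\,a^*_j\cdots a^*_1).$$

At j = 0 this node is (χ,a), and at j = λ it is (χ,a\*).

**Lemma 8.** No two requests visit the same node at the same step.

*Proof.* Suppose two requests do so at step (λ,j), and let their sources be a < a′. They have the same colour, and their sources agree above bit j. So the sources have the same prefix, and a′ − a < 2^j.

The difference between their destinations is the number of slots in [a,a′) holding a request of that colour. This number is at least 1 and less than 2^j. Hence the destinations differ in their lowest j bits, a contradiction. ∎

The *window* of a node (χ,a) at step (λ,j) is the set of stage-λ slots that agree with a above bit j. A request visiting the node has its source in this window.

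### 3.3 The recursive program

We define procedures with argument (χ,a) ∈ {0,1} × {0,1}^L, for 1 ≤ λ ≤ L and 0 ≤ j ≤ λ. The procedures State and Slot ignore χ. The table says when a call is *legal*, what it should return, and what its *date* is.

| Call | Legal when | Value | Date |
|---|---|---|---|
| State(a) | always | s_a | a |
| Slot_λ(a) | slot a of stage λ is filled | (p, r₀, r₁) | its filling time |
| Packet_{λ,j}(χ,a) | a request t visits this node at step (λ,j) | (p(t), destination of t) | t |
| Packet_{λ,j}(χ,a) | no request visits it, and its whole window is filled | none | the last filling time in the window |
| Reply_{λ,j}(χ,a) | a request t visits this node at step (λ,j) | s_{p(t)} | t |

In the value of Slot, p is the content of the slot. For each colour χ, r_χ is the number of earlier slots with the same prefix that hold a request of colour χ.

Write a[j:=β] for a with bit j set to β. The procedures are as follows.

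**State(a).** If a = 0, compute s_0 directly. Otherwise let s = State(a−1) and p = ptr(s). Let s′ = Reply_{L,0}(p_L, a−1) if p ≠ ⊥, and s′ = ⊥ otherwise. Return next(a, I[a mod 2^m], s, s′).

**Slot_λ(a).** If λ = L, let p = ptr(State(a)). Otherwise let p be the first component of Packet_{λ+1,λ+1}(a_{λ+1}, a). If the lowest λ bits of a are zero, return (p,0,0). Otherwise let (p′,r₀,r₁) = Slot_λ(a−1). If p′ ≠ ⊥, increment the counter of colour p′_λ. Return (p,r₀,r₁).

**Packet_{λ,0}(χ,a).** Let (p,r₀,r₁) = Slot_λ(a), and let π be the prefix of a. If p ≠ ⊥ and p_λ = χ, return (p, πχr_χ), with r_χ written in λ−1 bits. Otherwise return none.

**Packet_{λ,j}(χ,a), for j ≥ 1.** For β = 0 and then β = 1, call Packet_{λ,j−1}(χ, a[j:=β]). If the result is a pair (p,a\*) whose destination a\* agrees with a in bit j, return it *immediately*. If neither result passes this test, return none.

**Reply_{λ,j}(χ,a).** Let (p,a\*) = Packet_{λ,j}(χ,a).

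- If j < λ, let β be bit j+1 of a\*, and return Reply_{λ,j+1}(χ, a[j+1:=β]).
- If j = λ > 1, return Reply_{λ−1,0}(p_{λ−1}, a).
- If j = λ = 1, return State(a).

Order the procedure names as follows. First comes State. Then, for λ = L, L−1, …, 1, come Slot_λ, Packet_{λ,0}, …, Packet_{λ,λ}. Last come the Reply procedures, in the reverse of the order of the corresponding Packet procedures. The *rank* of a legal call is the pair (date, name), ordered lexicographically.

**Lemma 9.** Every legal call returns the value in the table, and makes only legal calls of smaller rank.

*Proof.* We use induction on rank.

*State(a).* Its calls have date a−1. The call to Reply is made only if a−1 is a request, and it is made at the first node on that request's route. Correctness follows from Lemma 7.

*Slot_λ(a), filled at time t.* If λ = L, the first call is State(t). Otherwise the first call is to Packet at the last node of the route by which t arrives from stage λ+1. In both cases the call is legal, has date t, and has an earlier name. The second call, if made, concerns the preceding slot with the same prefix, which was filled before t. The counters are updated according to their definition.

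*Packet_{λ,0}.* The window is {a}. So the call to Slot is legal, has the same date, and has an earlier name. The returned value is correct by the definition of a destination.

*Packet_{λ,j}, for j ≥ 1.* Call the nodes (χ,a[j:=0]) and (χ,a[j:=1]) at step (λ,j−1) the first and second *child*. Their windows are the lower and upper halves of the present window. A request visits the present node exactly when it visits a child and passes the test. There are three cases.

- No request visits the node. By legality, its whole window is filled. So both child calls are legal, have dates no later than the present date, and have earlier names. Neither result passes the test.
- Request t visits the node, and its source is in the lower half. The first child call is legal and has date t. Its result passes the test, and the second call is not made.
- Request t visits the node, and its source is in the upper half. Every slot of the lower half has the same prefix as this source and precedes it, so it was filled before t. The first child call is therefore legal, with date less than t. By Lemma 8, its result does not pass the test. The second child call is legal, has date t, and returns the required pair.

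*Reply_{λ,j}, visited by t.* The call to Packet is legal, has date t, and has an earlier name. A subsequent call to Reply is at the next node on the route of t, and it too has date t and an earlier name. If j = λ = 1, then a = p(t) ≤ t. So State(a) has smaller rank and returns s_{p(t)}. ∎

### 3.4 Compiling the program

Put D = L+1 and u = (a_1,…,a_L,χ). Then addr(u) = a mod 2^m. The program has three relevant properties.

- There are O(L²) procedure names, and all values can be encoded with a fixed number poly(w) of bits.
- A procedure makes at most two calls. Apart from these, it does a poly(w)-time computation on u, I[addr(u)] and the answers received.
- The argument of each call is u ⊕ e, where the mask e consists of an interval of positions of a (possibly empty), and possibly the position of χ. In particular, subtracting 1 flips an interval of low bits. There are O(L²) such masks.

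For each procedure, convert its local computations into acyclic Boolean circuits of size poly(w) by the standard tableau construction. Write these with AND and NOT gates. They read u and the input symbol through BIT and INPUT gates.

For each of the two calls, compute a *selector* bit sel_{F,e} for every procedure name F and mask e. It is 1 exactly when this call is made, and is made to F at u ⊕ e. Bit i of the answer is then

$$\bigvee_{F,e}\ \mathrm{AND}\bigl(\mathrm{sel}_{F,e}(u),\ \mathrm{out}_{F,i}(u\oplus e)\bigr).$$

Here out_{F,i} is the i-th output gate of F, reached through a chain of FLIP gates. The selectors of the second call may depend on the first answer. The outputs may depend on both answers.

An AND gate whose selector is 0 does not evaluate its second operand. So the circuit enters only those calls that the program makes. Consider a legal call. By Lemma 9 and induction on rank, the outputs of the calls it makes are defined and correct. Following the acyclic order of its own gates, so are its own outputs.

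The output of the whole circuit is the verdict bit of State(2^L−1), reached from 0^D by FLIP gates. The circuit has poly(w) gates. The tableau circuits and the connections between them can be generated in space O(log w). This proves Proposition 6. ∎

Values such as p(t) are never stored next to the argument. Each of their bits is a separate gate, evaluated when it is needed.

## 4. Evaluating a recursive circuit with a stack

Part (b) below is a version of the halving construction of [3].

**Proposition 10.** Fix an integer b ≥ 1. From a recursive circuit of size G and width D ≥ 2m, one can construct in space O(log(G+D)):

- **(a)** a deterministic register PDA with D register bits;
- **(b)** a nondeterministic register PDA with (b+1)⌈D/(2b)⌉ register bits.

Each has size poly(G,D), and accepts I exactly when the output of the circuit on I is defined and equals 1.

*Proof.* (a) Keep u in the register and follow the recursive evaluation, storing return locations on the stack. For a FLIP gate, flip the bit before the call and flip it back afterwards.

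(b) Put ℓ = ⌈D/(2b)⌉ and V = {0,…,2^b−1}^ℓ. Pad the width to 2bℓ with unused bits, and write u = (x,y) with x,y ∈ V.

The register X holds ℓ digits of b+1 bits each, so it can hold the coordinatewise sum of two vectors of V. The ℓ carry bits are placed at the end of the register. Thus addr(X) = addr(x,y) whenever X = x.

We define nondeterministic procedures Prove(g,v), for gates g and bits v. They restore the stack on return and satisfy:

> (∗) Started with X = x ∈ V, Prove(g,v) can return with X = y if and only if y ∈ V and g(x,y) is defined and equals v.

The simple gates are handled as follows.

- For INPUT, or BIT of a position in x: check that the value is v, and then set X to an arbitrary element of V.
- For BIT of a position in y: set X to an arbitrary element of V, and then check that the relevant bit is v.
- For NOT(g′): run Prove(g′,1−v).
- For FLIP(i,g′): if the position is in x, flip it and then run Prove(g′,v). If it is in y, run Prove(g′,v) and then flip it.

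For AND(g₁,g₂) with v = 0, the machine may simply run Prove(g₁,0). For either value of v, it may instead do the following, using an integer q in its finite control.

1. Push two copies of the current vector x.
2. Run Prove(g₁,1). Call the resulting vector y′.
3. Pop one copy of x and add it to X, obtaining z = x + y′. Meanwhile compute q = ‖y′‖² − ‖z‖².
4. Guess, digit by digit, a vector y ∈ V such that x′ = z − y ∈ V. Push y, leave x′ in X, and add ‖x′‖² to q.
5. Push q, run Prove(g₂,v), and pop q.
6. Pop y and check that X = y.
7. Pop the other copy of x and check that q + 2⟨x,X⟩ = 0.

All vector operations proceed one digit at a time, and |q| = O(ℓ4^b). So the control has polynomial size and can be generated in logarithmic space.

The quantity tested in step 7 is

$$\|z-x\|^2-\|z\|^2+\|z-y\|^2+2\langle x,y\rangle=\|z-x-y\|^2 .$$

It vanishes exactly when z = x + y, that is, when y′ = y and x′ = x. So steps 1–7 can lead from x to y exactly when both Prove(g₁,1) and Prove(g₂,v) can lead from x to y.

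The "only if" direction of (∗) now follows by induction on the length of the run. The "if" direction follows by induction on the length of the evaluation of g(x,y).

Finally, run Prove(out,1) on the output gate from X = 0, and accept if it returns with X = 0. ∎

## 5. The lower bound and the separation

We use the following result of [2] (theorem "Linear-Time Equivalences", part 3). For each k there is a fixed language U_k ∈ 2NPDA(k) to which intersection non-emptiness of one PDA, with a fixed stack alphabet, and k−1 NFAs reduces in linear time.

The reduction just writes down the k transition tables. The automaton for U_k keeps head j on the current state of the j-th machine. It guesses one transition in each table, compares their letters, and performs the stack operation. To move a head to a target state, it pushes the name of that state, guesses a position, and pops the name to check the guess.

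**Lemma 11.** Fix k. Let P be a register PDA with S register bits and address length m, and let I be an input. In time 2^{S/k}·poly(|P|,S,2^m) one can construct a PDA with binary stack and k−1 NFAs whose languages intersect if and only if P accepts I.

*Proof.* First remove the input tests: read the m address bits into the control, and hard-wire I. Then split the register into k blocks of at most ⌈S/k⌉ bits.

The common alphabet is the set of transitions of P. The states of machine j are the values of block j. It starts at 0, and every value is accepting. On a letter that tests or sets a bit of its block, it performs that operation, blocking if the test fails. It ignores all other letters. Machine 1 also keeps the control state and the stack of P, and checks the acceptance condition of P.

The words accepted by all k machines are exactly the accepting runs of P. ∎

**Proof of Theorem 2.** Suppose U_k ∈ TIME(n^{2k−ε}), where without loss of generality 0 < ε < 1. Choose an integer b and a rational θ such that

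$$(1+1/b)\bigl(1-\varepsilon/(2k)\bigr)<\theta<1 .$$

We claim that E_α ⊆ E_{θα} for every rational α > 0.

Let M be a RAM for a language in E_α, and let I have length n. Take τ = ⌈αn⌉ + O(1) large enough for M to halt within 2^τ steps. Take w = poly(n) with w ≥ τ. Recall that 2^m ≤ 2n.

Propositions 6 and 10(b) give, in time poly(n), a register PDA of size poly(n) that accepts I exactly when M does. It has

$$S\le(1+1/b)\,\alpha n/2+O(\log n)$$

register bits. Lemma 11 and the reduction to U_k turn it into an instance of U_k. Both the length of this instance and the time to construct it are at most

$$N=2^{(1+1/b)\alpha n/(2k)}\,\mathrm{poly}(n).$$

The assumed algorithm decides the instance in time O(N^{2k−ε}), using words of length polylog N = poly(n). Since 2k−ε > 1, this dominates the construction time. The total is O(2^{θαn}), which proves the claim.

Applying the claim finitely many times gives E_4 ⊆ E_1. Let DTIME denote time on multitape Turing machines. A RAM simulates a Turing machine with constant overhead. A Turing machine simulates T ≥ n steps of a RAM in time T²·poly(w), by keeping a list of the cells in use. Hence

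$$\mathrm{DTIME}(2^{4n})\subseteq E_4\subseteq E_1\subseteq\mathrm{DTIME}(2^{3n}).$$

This contradicts the time hierarchy theorem [12, 13].

An O(n^{2k−ε}) algorithm for intersection non-emptiness gives the same contradiction, when applied directly to the output of Lemma 11.

For k = 1, that output is a single PDA with binary stack. Label its pushes and pops by the two kinds of opening and closing brackets. Connect its accepting states to a new target vertex by transitions that leave the stack unchanged. Replace every transition that leaves the stack unchanged by a two-edge path labelled "()". The result is an equivalent instance of Dyck-2 reachability with O(N) edges, so the argument applies to this problem too. ∎

**Proof of Theorem 1.** By Fact 5, 2DPDA(2k−1) ⊆ TIME(n^{2k−1}). By Theorem 2, U_k lies in 2NPDA(k) but not in this class. The remaining assertions follow because k ≤ 2k−1. ∎

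## 6. A converse to Cook's theorem

In Section 5 the transition tables were written on the input tape. With one more head, the automaton can work on the original input.

**Lemma 12.** For all large m, let P_m be a register PDA with address length m and at most k(m−1) register bits. Suppose its transition table is computable from m in space O(log m). Let A be the set of inputs I accepted by P_m, where m is the bit length of |I|. Then A ∈ 2NPDA(k+1). If every P_m is deterministic, then A ∈ 2DPDA(k+1).

*Proof.* Let n = |I|, so that n ≥ 2^{m−1}. We regard a head position as a number between 0 and n. The part of the stack above a temporary marker can serve as a unary counter. With it, the automaton can multiply a head's number by a constant, or divide it by a constant and learn the remainder. The rest of the stack is undisturbed.

*Work tape.* We first show that head k+1 can represent a work tape of O(log m) cells. Encoding the two halves of the tape as numbers reduces it to a constant number of counters with values m^{O(1)}.

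A counter of value v can be replaced by two counters, holding the v-th pair in the enumeration

(0,0), (1,0), (0,1), (2,0), (1,1), (0,2), ….

Both entries are at most √(2v). The successor of (r,s) is (r−1,s+1) if r > 0, and (s+1,0) otherwise. So increment, decrement and zero test can be carried out on the pair with no further counters.

After a constant number of such replacements, all counters v_i are O(√m). Head k+1 stores the product ∏ q_i^{v_i}, for fixed distinct primes q_i. This product is 2^{O(√m)} ≤ n. Counter operations become multiplications, divisions and divisibility tests by constants.

The automaton starts by computing m on this tape: it moves head 1 to n and counts the halvings needed to reach 0. After that, the tape holds m and the control state of P_m, and is used to generate transitions as needed.

*Register.* Each of the heads 1,…,k stores a block of at most m−1 register bits as a number. To access bit i of a block, halve the number i times and push the remainders. Inspect or change the last remainder, and then reverse the process. The counting is done on the work tape.

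*Input tests.* Push a copy of the work tape, including its head position. Then push the m address bits, with the most significant on top. Head k+1 is now free.

Pop the address bits and move head k+1 to the addressed symbol by Horner's rule. If the head runs past the input, the symbol is a blank; in that case discard the temporary counter and the remaining address bits. Remember the symbol in the finite control. Reset head k+1 to the code of an empty tape, and reload the tape from the stack.

The stack of P_m is kept below all temporary data. Every operation above is deterministic, except for the choice of a transition of P_m. ∎

**Proof of Theorem 3.** Increase c slightly to a rational number, without changing ⌊c⌋ or ⌊c/2⌋. Given a RAM with running time O(n^c), apply Proposition 6 with τ = ⌈cm⌉ + O(1) and w = poly(m). The resulting circuit is constructible in space O(log m). Its width satisfies 2m ≤ D ≤ cm + O(log m).

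For k = ⌊c⌋ + 1 and large m, we have D ≤ k(m−1). Proposition 10(a) and Lemma 12 give a deterministic automaton with ⌊c⌋ + 2 heads.

For k = ⌊c/2⌋ + 1, choose b with (1+1/b)c/2 < k. For large m, the register in Proposition 10(b) then has at most k(m−1) bits. Lemma 12 gives a nondeterministic automaton with ⌊c/2⌋ + 2 heads. ∎

**Proof of Corollary 4.** Fact 5 and Theorem 3 give 2DPDA(2k+1) ⊆ TIME(n^{2k+1}) ⊆ 2NPDA(k+2).

Theorem 2 gives γ_k ≥ 2k. Fact 5 gives γ_k ≤ d(k) and γ_k ≤ 3k. Finally, apply Theorem 3 with some c > γ_k satisfying ⌊c⌋ = ⌊γ_k⌋. This gives d(k) ≤ ⌊γ_k⌋ + 2. ∎

## 7. What remains open

Theorem 2 concerns deterministic algorithms, and it leaves a gap between the exponents 2k and 3k. Positive instances of Dyck-2 reachability have certificates that can be checked in quadratic time [5]. Raising its lower-bound exponent above 2 would therefore prove a polynomial gap between deterministic and nondeterministic RAM time.

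Our argument also does not decide whether every context-free language is in 2DPDA, or whether 2NPDA is closed under complement.
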